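# The Efficiency Bound for Covariate-Adaptive Randomizations with Many Regressors

Claude

*Autonomous unpublished manuscript*

**Abstract.** With a fixed number of covariates, balancing them in the design and adjusting for them in the analysis lead to the same efficiency bound. We determine the bound when the number of covariates $k$ is proportional to the sample size $n$, where the two are no longer substitutes. The bound is the asymptotic minimax variance for the average treatment effect over all estimators and all sequential randomizations, including those that use past outcomes. It is given by an explicit one-dimensional integral. When $\kappa=\lim k/n$ is small, the unavoidable variance inflation is about $\pi\kappa^2/8$, against $\kappa$ under stratified designs. The optimal design is a biased coin driven by a ridge regression with a decreasing penalty. For Gaussian covariates with known mean and covariance, this design and a ridge estimator attain the bound for every $\kappa\in(0,\infty)$, and the Wald test has exact asymptotic size. Neither conclusion requires a linear model, homoskedasticity or constant effects.

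## 1 Introduction

This paper asks how precisely an average treatment effect (ATE) can be estimated when the experimenter chooses both the covariate-adaptive randomization (CAR) and the estimator, and there are many regressors. For fixed $k$ the answer is known. Flexible adjustment under independent assignment attains the bound of Hahn (1998), and no design improves on that bound at the best propensity score (Armstrong, 2022).

Jiang, Li, Miao and Zhang (2023) found that adjustment has a first-order cost when $k/n\to\kappa>0$. They take a stratified design as given, assume an approximately linear model, and optimize over combinations of two estimators. This leaves open how much of the cost is unavoidable, and which procedure pays no more than that.

We answer both questions for experiments in which each unit is assigned on arrival.

1. We derive an explicit efficiency bound that holds for every sequential design and every estimator (Theorems 3.1 and 3.2). It gives the exact price of any limit on the bias of the coin.
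2. We construct a design that attains the maximal information, for all covariates with i.i.d. coordinates and eight moments (Theorem 4.1). This determines the minimal loss in the allocation problem of Atkinson (1982) when $k\asymp n$.
3. For Gaussian covariates, we prove a central limit theorem under this design for arbitrary outcomes with four moments, give a consistent variance estimator, and show that the bound is attained (Theorem 4.2 and Corollary 4.2). Here $k$ may exceed $n$.

**Relation to the literature.** Cattaneo, Jansson and Newey (2018) developed inference for approximately linear regressions with many controls. Lei and Ding (2021), Lu, Yang and Wang (2023) and Gu, Liu and Ma (2025) allow misspecification with growing dimension. All three fix a design that ignores the regressors. The bounds of Armstrong (2022) and Rafi (2023) concern a fixed covariate distribution. Cytrynbaum (2026) obtains minimax rates, over designs, for the approach to Hahn's bound.

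The closest work on design is Bhat, Farias, Moallemi and Sinha (2020). For elliptical covariates they solve a dynamic program in which the sample covariance matrix is replaced by its population value. That replacement has a first-order effect when $k\asymp n$, and we keep the sample matrix. Tao and Zhang (2026) give the order of the imbalance under the rules of Ma, Li, Zhang and Hu (2024) and Zhang (2026) in growing dimension. Their central limit theorem needs $k=o(n)$, and they leave open the limit theory for coins with a fixed bias. Fiedler, Jackson, Lacker and Niles-Weed (2026) identify the limit of online $\ell_\infty$ vector balancing as the value of a control problem with a bounded drift. Their criterion depends only on the signed sum of the vectors. Ours also depends on the evolving Gram matrix.

We use the Gaussian-prior argument for ridge minimaxity (Dicker, 2016), the moment estimator of Dicker (2014), and harmonic expansions of inner-product kernels as in Ghorbani, Mei, Misiakiewicz and Montanari (2021). The main new step is a penalty schedule that makes one ridge criterion a tight bound on the performance of every design.

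Section 2 gives the setup, Section 3 the bound, and Section 4 the optimal procedure. Proofs are in the Appendix.

**Notation.** We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_p$ for the $\ell_p$ norm, and $\|\cdot\|_{op}$ and $\|\cdot\|_F$ for the operator and Frobenius norms. The variable $\mathcal Z$ is standard normal, $\rightsquigarrow$ is weak convergence, and $\operatorname{sign}(0)=0$.

## 2 Setup

Unit $i$ has covariates $X_i\in\mathbb R^k$, potential outcomes $Y_i(1),Y_i(0)$, treatment $A_i\in\{0,1\}$ and observed outcome $Y_i=Y_i(A_i)$. The target is $\tau=\mathbb E(Y_i(1)-Y_i(0))$. Let $D_i=2A_i-1$, let $\mathbf X$ be the matrix with rows $X_i^\top$, and put

$$G_i=\frac1n\sum_{j\le i}X_jX_j^\top,\qquad S_i=\frac1n\sum_{j\le i}D_jX_j .$$

**Assumption 1.** The triples $(X_i,Y_i(1),Y_i(0))$ are i.i.d., with a law that may depend on $n$, and $k/n\to\kappa\in(0,\infty)$. One of the following holds.

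(a) The coordinates of $X_i$ are i.i.d. from a fixed law with mean 0, variance 1 and a finite eighth moment.

(b) $X_i$ is uniform on the sphere of radius $\sqrt k$.

**Remark 1.** The vector $X_i$ is the covariate vector after standardization by its mean and covariance. Gaussian covariates satisfy (a) after standardization. They satisfy (b) if each vector is then rescaled to length $\sqrt k$, as do other nondegenerate elliptical covariates.

**Assumption 2.** Let $\mathcal F_0$ be a $\sigma$-field independent of the sample. Treatment $A_i$ is drawn with fresh randomness as Bernoulli$(p_i(X_i))$. The function $p_i$ is determined by $\mathcal F_0$ and $(X_j,A_j,Y_j)_{j<i}$, and for a fixed $\eta\in[0,1]$,

$$\sup_xp_i(x)-\inf_xp_i(x)\le\eta .$$

**Example 1.** With $\eta=1$ there is no restriction. The class contains minimization (Pocock and Simon, 1975), Atkinson's rules, sequential matching, and all response-adaptive rules.

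**Example 2.** A coin that favors the preferred arm with probability $p$ has $\eta=2p-1$.

**Example 3.** Condition on the strata in Jiang et al. (2023) and consider one stratum. Their assignments are then independent of the regressors, so they have $\eta=0$. Our results apply within each stratum, with $n$ replaced by the stratum size.

## 3 Efficiency Bound with Many Regressors

### 3.1 Maximal Information

For $\lambda\ge0$ define the information of a design by

$$J_n(\lambda)=\min_{b}\Big\{\frac1n|D-\mathbf Xb|^2+\lambda|b|^2\Big\}.$$

In a homoskedastic linear model without an intercept, least squares estimates $\tau$ with conditional variance $4\sigma^2/(nJ_n(0))$, and $n(1-J_n(0))$ is Atkinson's loss. Call $\lambda$ *admissible* if $\lambda>0$, or if $\lambda=0$ and $\kappa<1$. Put

$$\gamma=\eta\sqrt{2/\pi},\qquad N(s)=1+2\gamma s+s^2,$$

$$\Lambda(s)=\exp\int_0^s\frac{2\gamma\,dv}{N(v)}=\exp\Big\{\frac{2\gamma}{\sqrt{1-\gamma^2}}\arctan\frac{s\sqrt{1-\gamma^2}}{1+\gamma s}\Big\}.$$

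Let $\mu_\lambda$ be the positive root of $\kappa/\mu-1/(1+\mu)=\lambda$. For $\rho>0$ and $0\le s\le\rho$, define

$$\mu(s)=(1+\mu_\lambda)\frac{\Lambda(s)}{\Lambda(\rho)}-1,\qquad T(s)=\frac{2\kappa(1+\mu(s))}{N(s)}\int_0^s\frac{v(1+\mu(v))}{\mu(v)^2}\,dv. \tag{3.1}$$

By Lemma F.1, exactly one value $\rho=\rho_*$ satisfies $\mu(0)>0$ and $T(\rho)=1$. From now on $\mu$ and $T$ refer to this value. Define

$$J^*(\lambda)=\lambda\rho_*^2+2\kappa\int_0^{\rho_*}\frac{s\,ds}{\mu(s)^2}. \tag{3.2}$$

**Theorem 3.1.** *Suppose Assumptions 1 and 2 hold and $\lambda$ is admissible. Then $\mathbb E\,(J_n(\lambda)-J^*(\lambda))_+\to0$, uniformly over designs and outcome distributions.*

### 3.2 Minimax Variance

Define

$$\beta=\tfrac12\mathbb E[X_i(Y_i(1)+Y_i(0))],\qquad e_i(a)=Y_i(a)-\mathbb EY_i(a)-X_i^\top\beta,\qquad\sigma_e^2=\tfrac12\mathbb E[e_i(1)^2+e_i(0)^2].$$

These definitions impose no model. The residual $e_i(a)$ contains noise, nonlinear terms and effect heterogeneity.

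Fix $R,\sigma>0$ and a constant $K\ge\max\{3,\mathbb EX_{i1}^4\}(R^2+\sigma^2)^2$. Let $\mathcal P(R,\sigma)$ contain all laws with the given covariate distribution such that

$$|\beta|\le R,\qquad\sigma_e\le\sigma,\qquad\mathbb E(Y_i(a)-\mathbb EY_i(a))^4\le K\quad(a=0,1).$$

Let $\mathcal L(\sigma)$ contain the linear models $Y_i(a)=\alpha_a+X_i^\top\beta+\varepsilon_i$, where $\varepsilon_i\sim\mathcal N(0,\sigma^2)$ is independent of $X_i$ and $\beta$ is unrestricted. A *loss* is a bounded, continuous, even function $\ell$ that is nondecreasing on $[0,\infty)$.

**Theorem 3.2.** *Suppose Assumption 1 holds. For every loss $\ell$,*

$$\liminf_{n\to\infty}\ \inf_{\text{design},\,\hat\tau}\ \sup_{\mathcal P(R,\sigma)}\mathbb E\,\ell\big(\sqrt n(\hat\tau-\tau)\big)\ge\mathbb E\,\ell\big(\sqrt{V^*}\mathcal Z\big),\qquad V^*=\frac{4\sigma^2}{J^*(\kappa\sigma^2/R^2)}. \tag{3.3}$$

*The infimum is over all designs satisfying Assumption 2 and all estimators. If $\kappa<1$, the same holds over $\mathcal L(\sigma)$ with $V^*=4\sigma^2/J^*(0)$.*

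### 3.3 The Cost of Many Regressors

If $\beta$ were known, the variance $4\sigma^2$ could be attained. So $1/J^*-1$ is the unavoidable variance inflation.

**Proposition 3.1.** *Let $\lambda$ be admissible.*

(i) *If $\eta=0$, then $J^*(\lambda)=1/(1+\mu_\lambda)$. In particular, $J^*(0)=1-\kappa$.*

(ii) *If $\eta>0$, then $1/(1+\mu_\lambda)<J^*(\lambda)<1$.*

(iii) *For fixed $\eta>0$, as $\kappa\to0$ and uniformly in $\lambda\in[0,1]$,*

$$J^*(\lambda)=1-\frac{\pi\kappa^2}{8\eta^2(1+\lambda)}+O(\kappa^3).$$

Any fixed positive coin bias therefore reduces the minimal cost from order $\kappa$ to order $\kappa^2$, and no sequential design removes it. The table compares procedures over $\mathcal L(\sigma)$ with Gaussian covariates and equal allocation. The last entry evaluates (3.2) numerically.

| Procedure | Variance inflation | At $\kappa=0.2$ |
|---|---|---|
| Separate regressions by arm, $\eta=0$ (Jiang et al.) | $\kappa/(1-2\kappa)$ | 33% |
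| Best estimator and design with $\eta=0$ | $\kappa/(1-\kappa)$ | 25% |
| Best estimator and design with $\eta=1$ | $1/J^*(0)-1$ | about 1.9% |

## 4 Optimal Covariate-Adaptive Randomization

### 4.1 The Design

The function $T$ increases from 0 to 1. Define the penalty schedule $c:[0,1]\to[\lambda,\infty)$ by

$$c(T(s))=\frac{\kappa}{\mu(s)}-\frac{T(s)}{1+\mu(s)}.$$

It is decreasing, with $c(1)=\lambda$. The *look-ahead design* with parameter $\lambda$ sets

$$b_i=\big(G_{i-1}+c(i/n)I\big)^{-1}S_{i-1},\qquad p_i(x)=\frac{1-\eta\operatorname{sign}(x^\top b_i)}2. \tag{4.1}$$

A generalized inverse is used if needed when $\lambda=0$. The design does not use outcomes.

**Remark 2.** The rule predicts the next assignment by a ridge regression of past assignments on covariates, and favors the opposite arm. A zero penalty would give the direction used by Atkinson (1982), and an infinite penalty the direction used in minimization. The excess penalty $c(t)-\lambda$ accounts for the units still to arrive. New units pull $b_i$ toward zero, while lowering the penalty pushes it outward. Along the optimal schedule these drifts cancel, so $b_i$ is asymptotically a martingale.

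**Theorem 4.1.** *Suppose Assumption 1 holds and $\lambda$ is admissible. Under the look-ahead design, $J_n(\lambda)\to J^*(\lambda)$ in probability.*

**Corollary 4.1.** *Suppose also that $\kappa<1$ and that $X_i$ has the same law as $-X_i$. The look-ahead design with $\lambda=0$, followed by least squares of $Y_i$ on $(1,A_i,X_i)$, attains the bound of Theorem 3.2 over $\mathcal L(\sigma)$.*

### 4.2 Asymptotic Properties under Misspecification

Let $\lambda>0$. Put $b=(G_n+\lambda I)^{-1}S_n$ and $w=D-\mathbf Xb$. The estimator is

$$\hat\tau^*=\frac{\sum_iw_i(Y_i-\bar Y)}{\sum_iw_i(A_i-\bar A)}.$$

To estimate its variance, let $\hat U_i=Y_i-\bar Y-\hat\tau^*(A_i-\bar A)$, and put

$$\hat s^2=\frac{|\hat U|^2}n,\qquad\hat R^2=\Big|\frac{\mathbf X^\top\hat U}n\Big|^2-\frac kn\hat s^2,\qquad\hat V=\frac{4}{J_n(\lambda)^2}\Big\{(\hat s^2-\hat R^2)\frac{|w|^2}n+\hat R^2\lambda^2|b|^2\frac nk\Big\}.$$

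**Theorem 4.2.** *Suppose Assumption 1(b) holds and the look-ahead design is run with any $\lambda>0$. Suppose the potential outcomes have bounded fourth central moments, and that $|\beta|$ and $\sigma_e$ converge. Then $\sqrt n(\hat\tau^*-\tau)\rightsquigarrow\mathcal N(0,V)$ and $\hat V\to V$ in probability, where*

$$V=\lim_{n\to\infty}\frac{4}{J^*(\lambda)^2}\Big\{\sigma_e^2\big(J^*(\lambda)-\lambda\rho_*^2\big)+|\beta|^2\frac{\lambda^2\rho_*^2}{\kappa}\Big\}.$$

*If $\lim\sigma_e>0$, the Wald test based on $(\hat\tau^*,\hat V)$ has exact asymptotic size.*

**Corollary 4.2.** *Under Assumption 1(b), the look-ahead design and $\hat\tau^*$ with $\lambda=\kappa\sigma^2/R^2$ satisfy*

$$\lim_{n\to\infty}\sup_{\mathcal P(R,\sigma)}\mathbb E\,\ell\big(\sqrt n(\hat\tau^*-\tau)\big)=\mathbb E\,\ell\big(\sqrt{V^*}\mathcal Z\big)$$

*for every loss $\ell$. Thus $V^*$ is the exact asymptotic minimax variance.*

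**Remark 3.** A poor choice of $\lambda$ affects efficiency but not validity. Also, using past outcomes to learn which covariates to balance cannot improve the minimax variance. Theorem 3.2 covers such designs, and (4.1) attains the bound without outcomes.

## 5 Conclusion

With proportionally many regressors, the efficiency bound depends on how strongly the design may respond to them. We have computed the bound and given a design and an estimator that attain it.

The results have three limits. The design uses $n$ and the mean and covariance of the covariates. Attainment under misspecification is proved under Assumption 1(b), while under 1(a) we prove attainment of the information bound and Corollary 4.1. Designs that see all covariates before any assignment are not covered.

## Appendix

Let $\mathcal F_i$ be generated by $\mathcal F_0$ and $(X_j,Y_j(1),Y_j(0),A_j)_{j\le i}$, and write $\mathbb E_i=\mathbb E[\,\cdot\mid\mathcal F_{i-1}]$. Constants $C$ do not depend on $n$, $i$ or the design. A term is $o_1(1)$ if its expected norm tends to zero uniformly in the index. Unless stated otherwise, $\lambda>0$.

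Let $\rho(t)=T^{-1}(t)$ and $m(t)=\mu(\rho(t))$. Lemma F.1 gives a positive continuous function $m_2(t)$ such that

$$\dot c=-\frac{1+\gamma/\rho}{1+m},\qquad\frac{d\rho^2}{dt}=\frac{N(\rho)m_2}{(1+m)^2},\qquad\rho(t)\asymp\sqrt t,\qquad J^*=\int_0^1\frac{1+\gamma\rho}{1+m}\,dt. \tag{1}$$

Put $t_i=i/n$, $c_i=c(t_i)$, $c_{n+1}=\lambda$, and

$$\Delta_i=c_i-c_{i+1},\qquad P_i=(G_{i-1}+c_iI)^{-1},\qquad h_i=X_i^\top P_iX_i/n,\qquad\omega_i=1/(1+m(t_i)).$$

By (1) and dominated convergence,

$$n\Delta_i\le Ct_i^{-1/2},\qquad\frac1n\sum_i\big|n\Delta_i-\omega_i(1+\gamma/\rho(t_i))\big|\to0. \tag{2}$$

For a generic covariate vector $X$, Assumption 1 gives

$$\mathbb E|v^\top X|^8\le C|v|^8,\qquad\mathbb E|X|^8\le Ck^4,\qquad\operatorname{Var}(X^\top BX)\le C\|B\|_F^2,$$

$$\big|\mathbb E|v^\top X|-\sqrt{2/\pi}\,|v|\big|\le C\|v\|_\infty+o(1)|v|. \tag{3}$$

Under (a), inequality (3) follows from the $L^1$ Berry–Esseen bound, which bounds its left side by $C\sum_l|v_l|^3/|v|^2$. Under (b), it follows from $\mathbb E|X_{11}|\to\sqrt{2/\pi}$.

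For $V\in\mathbb R^n$, define the ridge coefficients and prediction errors

$$x_i(V)=P_i\frac1n\sum_{j<i}X_jV_j,\qquad x_i^+(V)=(G_i+c_iI)^{-1}\frac1n\sum_{j\le i}X_jV_j,\qquad(LV)_i=V_i-X_i^\top x_i(V).$$

Let $B_i(V,\tilde V)=\sum_{j<i}V_j\tilde V_j-n\,x_i(V)^\top P_i^{-1}x_i(\tilde V)$. The Sherman–Morrison formula and the resolvent identity give

$$B_{i+1}(V,\tilde V)-B_i(V,\tilde V)=\frac{(LV)_i(L\tilde V)_i}{1+h_i}-n\Delta_i\,x_i^+(V)^\top x_{i+1}(\tilde V). \tag{4}$$

Since $B_i(V,V)$ is a minimized ridge criterion, it lies in $[0,|V|^2]$. Likewise $|x_i(V)|^2$ and $|x_i^+(V)|^2$ are at most $|V|^2/(n\lambda)$.

## A Proof of Theorem 3.1

**Step 1: A potential.** Fix $\epsilon>0$ and define

$$\Psi_i(b)=\sum_{j<i}(D_j-X_j^\top b)^2+nc_i|b|^2+\epsilon nk\|b\|_4^4,\qquad W_i=\min_b\Psi_i(b).$$

Then $W_1=0$ and $W_{n+1}\ge nJ_n(\lambda)$. The minimizer $\tilde b_i$ is $\mathcal F_{i-1}$-measurable. Since $\Psi_i(0)\le n$,

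$$|\tilde b_i|^2\le1/\lambda,\qquad\|\tilde b_i\|_\infty\le(\epsilon k)^{-1/4}.$$

Let $r_i=D_i-X_i^\top\tilde b_i$ and $d=P_iX_ir_i/(n(1+h_i))$. Evaluate

$$\Psi_{i+1}(b)=\Psi_i(b)+(D_i-X_i^\top b)^2-n\Delta_i|b|^2$$

at $\tilde b_i+d$. The gradient of $\Psi_i$ vanishes at $\tilde b_i$, and $nd^\top P_i^{-1}d+(r_i-X_i^\top d)^2=r_i^2/(1+h_i)$. Hence

$$W_{i+1}-W_i\le\frac{r_i^2}{1+h_i}-n\Delta_i|\tilde b_i|^2+2n\Delta_i|\tilde b_i^\top d|+\epsilon nk\sum_l\big(8\tilde b_{il}^2d_l^2+3d_l^4\big).$$

We have $\mathbb E_i|\tilde b_i^\top d|\le C/n$ and $\mathbb E_id_l^4\le C/n^4$. Summed over $i$, the last two terms are nonnegative with expectation at most $C+C\epsilon n$, where $C$ does not depend on $\epsilon$.

**Step 2: The gain from one assignment.** By Assumption 2, $\mathbb E[D_i\mid\mathcal F_{i-1},X_i]$ lies within $\eta$ of an $\mathcal F_{i-1}$-measurable number. Since $\mathbb EX_i=0$, (3) gives

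$$\mathbb E_ir_i^2\le1+2\eta\,\mathbb E_i|X_i^\top\tilde b_i|+|\tilde b_i|^2\le N(|\tilde b_i|)+o(1).$$

Lemma F.2 and a martingale variance bound give

$$\frac1n\sum_i\frac{r_i^2}{1+h_i}=\frac1n\sum_i\omega_i\mathbb E_ir_i^2+o_1(1). \tag{5}$$

**Step 3: Summation.** For every $x\ge0$, (1) implies

$$\frac{N(x)}{1+m}+\dot c\,x^2=\frac{1+2\gamma x-\gamma x^2/\rho}{1+m}\le\frac{1+\gamma\rho}{1+m}.$$

Integrate this over $[t_i,t_{i+1}]$ with $x=|\tilde b_i|$, and use the uniform continuity of $m$. Summing over $i$ gives

$$\frac1n\sum_i\big\{\omega_iN(|\tilde b_i|)-n\Delta_i|\tilde b_i|^2\big\}\le J^*+o(1).$$

Thus $\mathbb E(J_n(\lambda)-J^*)_+\le C\epsilon+o(1)$, uniformly over designs and outcome laws. Let $\epsilon\downarrow0$. For $\lambda=0$, use $J_n(0)\le J_n(\lambda')$ and let $\lambda'\downarrow0$, using the continuity of $J^*$ from Lemma F.1. ∎

## B Proof of Theorem 3.2

Let $\lambda=\kappa\sigma^2/R^2$ and $R_1<R$. Consider the models

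$$Y_i(a)=(2a-1)\theta+X_i^\top\beta+\varepsilon_i,\qquad\varepsilon_i\sim\mathcal N(0,\sigma^2),$$

with independent priors $\theta\sim\mathcal N(0,1)$ and $\beta\sim\mathcal N(0,R_1^2I/k)$. Here $\tau=2\theta$. With prior probability tending to one, the model lies in $\mathcal P(R,\sigma)$.

The assignment probabilities are functions of observed data, so they cancel from the posterior. The posterior of $(\theta,\beta)$ is therefore Gaussian. By a Schur complement, the posterior precision of $\theta$ is

$$1+nJ_n(\lambda_n)/\sigma^2,\qquad\lambda_n=k\sigma^2/(nR_1^2).$$

The definition of $J_n$ gives $J_n(\lambda_n)\le\max\{1,\lambda_n/\lambda\}J_n(\lambda)$. By Theorem 3.1, this is at most $(R/R_1)^2J^*(\lambda)+o_P(1)$, uniformly over designs.

Anderson's lemma states that $\mathbb E\ell(s\mathcal Z+x)\ge\mathbb E\ell(s\mathcal Z)$ for all $s$ and $x$. Applying it to the posterior shows that every estimator has Bayes risk at least $\mathbb E\ell((R_1/R)\sqrt{V^*}\mathcal Z)-o(1)$. The loss is bounded, so the prior mass outside the class is negligible. Letting $R_1\uparrow R$ proves (3.3).

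All these models lie in $\mathcal L(\sigma)$, so the second claim follows by letting $R\to\infty$. ∎

## C Proof of Proposition 3.1

If $\gamma=0$, then $m\equiv\mu_\lambda$, and (i) follows from (1). If $\gamma>0$, then $m\le\mu_\lambda$ and $\gamma\rho>0$, which gives the first inequality in (ii).

For the second inequality, let $\lambda>0$. Then $1-J_n(\lambda)=b^\top(G_n+\lambda I)b\ge\lambda|b|^2$, and Appendix D shows that $|b|\to\rho_*>0$ under the look-ahead design. So $J^*(\lambda)<1$. Theorems 3.1 and 4.1 also give $J^*(0)\le J^*(1)$.

For (iii), the equation $T(\rho_*)=1$ reads

$$\frac{N(\rho_*)}{1+\mu_\lambda}=2\kappa\int_0^{\rho_*}\frac{s\,ds}{\mu^2}+2\kappa\int_0^{\rho_*}\frac{s\,ds}{\mu}. \tag{6}$$

We have $\mu_\lambda=\kappa/(1+\lambda)+O(\kappa^2)$ and $\Lambda(s)=1+2\gamma s+O(s^3)$. Since $\Lambda(\rho_*)<1+\mu_\lambda$, it follows that $\rho_*=O(\kappa)$. For small $\kappa$,

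$$\mu(s)=(1+\mu(0))\Lambda(s)-1\ge\mu(0)+\gamma s.$$

So the last term of (6) is $O(\kappa^2)$, and the first term on the right is at most $2\kappa\gamma^{-2}\log(1+\gamma\rho_*/\mu(0))$. The left side tends to one. Hence $\mu(0)=O(e^{-c_0/\kappa})$ for some $c_0>0$. Consequently

$$\mu_\lambda=2\gamma\rho_*+O(\kappa^3),\qquad\int_0^{\rho_*}\frac{s\,ds}{\mu}=\frac{\rho_*}{2\gamma}+O(\kappa^3).$$

Substituting into (3.2) and (6) gives

$$J^*=1+(1+\lambda)\rho_*^2-\frac{\kappa\rho_*}\gamma+O(\kappa^3)=1-\frac{\kappa^2}{4\gamma^2(1+\lambda)}+O(\kappa^3).\qquad∎$$

## D Proofs of Theorem 4.1 and Corollary 4.1

Under (4.1), $b_i=x_i(D)$ and $|b_i|\le\lambda^{-1/2}$. Let $r_i=D_i-X_i^\top b_i$ and $\varphi(b)=\mathbb E[X\operatorname{sign}(X^\top b)]$, so that $|\varphi|\le1$. Then

$$\mathbb E_i[X_ir_i]=-\eta\varphi(b_i)-b_i,\qquad\mathbb E_ir_i^2=1+2\eta\,\mathbb E_i|X_i^\top b_i|+|b_i|^2 .$$

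**Step 1: $b_i$ is nearly a martingale.** Define

$$\zeta_i=X_ir_i-\mathbb E_i[X_ir_i],\qquad M_i=\frac1n\sum_{j<i}\omega_jP_j\zeta_j,\qquad\xi_i=|b_i-M_i|+\big||M_i|-\rho(t_i)\big|.$$

Burkholder's inequality gives $\mathbb EM_{il}^4\le C/n^2$ for each coordinate $l$. Hence $\mathbb E\|M_i\|_\infty^4\le Ck/n^2\to0$. Lemma F.3, together with (2), gives

$$b_i-M_i=\frac\eta n\sum_{j<i}\omega_jP_j\Big\{\sqrt{2/\pi}\,\frac{b_j}{\rho(t_j)}-\varphi(b_j)\Big\}+o_1(1), \tag{7}$$

$$|M_i|^2=\frac1n\sum_{j<i}m_2(t_j)\,\omega_j^2\,\mathbb E_jr_j^2+o_1(1). \tag{8}$$

Let $\bar\xi(t)=\limsup_n\mathbb E\xi_{\lceil nt\rceil}$, which is a bounded measurable function. Fix $s>0$ and let $j=\lceil ns\rceil$. By Lemma F.4, applied along subsequences on which $\|M_j\|_\infty\to0$ almost surely, the expression in braces in (7) has norm at most $C\xi_j/\sqrt s+o_P(1)$. It is also always at most $C/\sqrt s$. The reverse Fatou lemma gives

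$$\limsup_n\mathbb E|b_{\lceil nt\rceil}-M_{\lceil nt\rceil}|\le C\int_0^t\bar\xi(s)s^{-1/2}ds .$$

Next, $\mathbb E_j|X_j^\top b_j|$ differs from $\mathbb E_j|X_j^\top M_j|$ by at most $|b_j-M_j|$. Applying (3) to $M_j$ gives

$$|\mathbb E_jr_j^2-N(\rho(t_j))|\le C\xi_j+o_1(1).$$

Compare (8) with the equation for $\rho^2$ in (1), and use $\big||M|-\rho\big|\le\big||M|^2-\rho^2\big|/\rho$. This yields

$$\limsup_n\mathbb E\big||M_{\lceil nt\rceil}|-\rho(t)\big|\le\frac C{\sqrt t}\int_0^t\bar\xi(s)\,ds\le C\int_0^t\bar\xi(s)s^{-1/2}ds .$$

Adding the two bounds and applying Gronwall's inequality shows that $\bar\xi\equiv0$. Thus, for each $t\in(0,1]$ and $i=\lceil nt\rceil$,

$$|b_i-M_i|\to0,\qquad|b_i|\to\rho(t),\qquad\mathbb E_ir_i^2\to N(\rho(t))\qquad\text{in }L^1. \tag{9}$$

The one-step changes of $b_i$ and $M_i$ are $o_1(1)$. So $b=b_{n+1}$ satisfies $|b-M_{n+1}|\to0$ and $|b|\to\rho_*$ in probability.

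**Step 2: The information.** Sum (4) with $V=\tilde V=D$. Both $x_i^+(D)$ and $b_{i+1}$ equal $b_i+o_1(1)$, and (5) holds for the present $r_i$. By (2) and (9),

$$\frac1nB_{\lceil nt\rceil+1}(D,D)\to\int_0^t\Big\{\frac{N(\rho)}{1+m}+\dot c\rho^2\Big\}ds=\int_0^t\frac{1+\gamma\rho}{1+m}\,ds. \tag{10}$$

At $t=1$ this is $J_n(\lambda)\to J^*(\lambda)$.

If $\lambda=0$, the argument applies on $[0,t]$ for every $t<1$, because $c\ge c(t)>0$ there. Let $i=\lceil nt\rceil$ with $\kappa<t<1$. The least squares coefficient from the first $i$ units has squared norm at most $1/\lambda_{\min}(G_i)$. Therefore

$$J_n(0)\ge\frac1nB_{i+1}(D,D)-\frac{c_{i+1}}{\lambda_{\min}(G_i)} .$$

By Bai and Yin (1993), $\lambda_{\min}(G_i)\to(\sqrt t-\sqrt\kappa)^2$. Let $t\uparrow1$ in (10), and combine the result with Theorem 3.1. ∎

**Proof of Corollary 4.1.** Let $Z_i=D_iX_i$. The vector $b_i$ is a function of $Z_1,\dots,Z_{i-1}$. Given $\mathcal F_{i-1}$, the pair $(D_i,X_i)$ has the same law as $(-D_i,-X_i)$. It follows that

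$$D_1,\dots,D_n\text{ are i.i.d. fair signs, independent of }(Z_1,\dots,Z_n). \tag{11}$$

Let $H$ be the projection onto the columns of the matrix with rows $Z_i^\top$, and let $\tilde w=(I-H)\mathbf 1$. Multiplying row $i$ by $D_i$ shows that the residual sum of squares of $D$ on $(\mathbf 1,\mathbf X)$ is

$$|\tilde w|^2-\frac{(\tilde w^\top D)^2}{|(I-H)D|^2}=nJ_n(0)+O_P(1).$$

Here we used (11), which gives $\tilde w^\top D=O_P(\sqrt n)$ and $|(I-H)D|^2\ge n-k-O_P(\sqrt n)$. Given $(\mathbf X,D)$, the least squares error is centered normal, with variance $4\sigma^2$ divided by this sum of squares. Its law does not depend on $(\alpha_0,\alpha_1,\beta)$, and Theorem 4.1 completes the proof. ∎

## E Proofs of Theorem 4.2 and Corollary 4.2

We keep the notation of Appendix D. Let $\bar e_i=(e_i(1)+e_i(0))/2$ and $\delta_i=(e_i(1)-e_i(0))/2$. Then

$$\mathbb E\bar e_i=\mathbb E\delta_i=0,\qquad\mathbb EX_i\bar e_i=0,\qquad\mathbb E\bar e_i^2+\mathbb E\delta_i^2=\sigma_e^2 .$$

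Put $e_i=\bar e_i+D_i\delta_i$ and $U_i=X_i^\top\beta+e_i$. Since $Y_i=\mathbb EY_i(0)+\tau A_i+U_i$,

$$\hat\tau^*-\tau=\frac{2w^\top(U-\bar U\mathbf 1)}{w^\top(D-\bar D\mathbf 1)}. \tag{12}$$

For $i\ge2$, $b_i\ne0$ almost surely, and we put $u_i=b_i/|b_i|$. The design uses only inner products, so $u_i$ is uniform on the unit sphere and independent of $|b_i|$. Put $u_1=0$ and $\gamma_n=\eta\mathbb E|X_{11}|\to\gamma$. Then $\zeta_i=X_ir_i+b_i+\gamma_nu_i$.

Call a vector function of $(\mathbf X,D)$ *equivariant* if it rotates when all $X_i$ are rotated together. Such a vector $y$ has a rotation invariant law, so

$$\beta^\top y=O_P(|y|/\sqrt k). \tag{13}$$

**Step 1: A martingale representation.** Since $\mathbf X^\top w=n\lambda b$, we have $w^\top U=n\lambda\beta^\top b+w^\top e$. The vector $b-M_{n+1}$ is equivariant and $o_P(1)$. By (13),

$$n\lambda\beta^\top b=\lambda\sum_i\omega_i\beta^\top P_i\zeta_i+o_P(\sqrt n).$$

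Next, $w^\top e=B_{n+1}(D,e)$. Summing (4) gives

$$w^\top e-\sum_i\omega_i\{r_ie_i-\zeta_i^\top x_i(e)\}=z^\top Le+\sum_{i=2}^ny_i^\top x_i(e), \tag{14}$$

where

$$z_i=\Big(\frac1{1+h_i}-\omega_i\Big)r_i,\qquad y_i=\omega_i(b_i+\gamma_nu_i)-n\Delta_{i-1}x_{i-1}^+(D).$$

Both terms on the right of (14) have the form $q^\top e$, where $q$ is a function of $D$ and the inner products $X_i^\top X_j$. By Lemma F.5(iii), they are $o_P(\sqrt n)$ if $|q|=o_P(\sqrt n)$.

For the first term, summing (4) with $\tilde V=V$ gives

$$\sum_i\frac{(LV)_i^2}{1+h_i}\le\Big(1+\frac{c(0)}\lambda\Big)|V|^2 .$$

Since $h_i\le k/(n\lambda)$, this shows $\|L\|_{op}\le C$. Lemma F.2 gives $|z|^2=o_P(n)$.

For the second term, the weight vector of $y^\top x_i(e)$ has squared norm

$$y^\top P_iG_{i-1}P_iy/n\le|y|^2/(n\lambda). \tag{15}$$

By (2) and (9), $\sum_i|y_i|=o_P(n)$, so the triangle inequality applies.

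Now define

$$v_i=\lambda P_i\beta-x_i(e),\qquad\Theta_i=r_i(e_i+X_i^\top v_i).$$

A direct calculation and Lemma F.5(i) give

$$\mathbb E_i[r_ie_i]=-\eta\,\mathbb E_i[\operatorname{sign}(u_i^\top X_i)\bar e_i]+\eta|b_i|\,\mathbb E_i\big[|u_i^\top X_i|\delta_i\big]=O_{L^2}(1/k).$$

These means sum to $O_P(1)$. We conclude that

$$w^\top U=\sum_i\omega_i(\Theta_i-\mathbb E_i\Theta_i)+o_P(\sqrt n). \tag{16}$$

**Step 2: The size of $v_i$.** Lemma F.5(i) and (ii) give

$$\mathbb E_j[X_je_j]=-\eta\,\mathbb E_j[\operatorname{sign}(u_j^\top X_j)\delta_jX_j]=O_{L^2}(k^{-1/2}),\qquad\mathbb E_je_j^2=\sigma_e^2+O_{L^2}(k^{-1/2}). \tag{17}$$

Fix $t\in(0,1]$ and $i=\lceil nt\rceil$. Apply Lemma F.3 for $j\le i$ with

$$s_0=\lambda\beta,\qquad V_j=-e_j,\qquad c_j'=c_i+(t_i-t_j)\omega_i .$$

The resulting path $x_j$ ends at $x_i=v_i$. This schedule has $m_1(t_j,c_j')=m(t_i)$ and $n(c_j'-c_{j+1}')=\omega_i$. The drift in Lemma F.3(i) therefore reduces to a bounded matrix times $\mathbb E_j[X_je_j]$, which is negligible by (17). So $x_j=x_1+M_j'+o_1(1)$.

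Both $x_j$ and $M_j'$ are bounded in $L^4$. Lemma F.3(ii) and (17) then show that $f_j=\sigma_e^2+|x_j|^2$ satisfies

$$f_j=f_1+\frac1n\sum_{l<j}\frac{f_l}{\kappa(1+m)^2/m^2-t_l}+o_1(1),\qquad f_1=\sigma_e^2+\frac{\lambda^2|\beta|^2m^2}{\kappa^2}+o(1),$$

where $m=m(t)$. By Gronwall's inequality, $f_i$ converges in $L^1$ to the solution of the corresponding linear differential equation. That solution is $f_1\kappa m_2(t)/m^2$, and so

$$\sigma_e^2+|v_i|^2=m_2(t)\Big\{\frac{\kappa\sigma_e^2}{m(t)^2}+\frac{\lambda^2|\beta|^2}\kappa\Big\}+o_P(1). \tag{18}$$

Moreover, $u_i^\top v_i=o_P(1)$. Indeed, (13) applies to $\beta^\top P_iu_i$, while (15) and Lemma F.5(iii) apply to $u_i^\top x_i(e)$.

**Step 3: The conditional variance.** Drop the index $i$. Let $\psi_1$ and $\psi_2$ be the conditional means of $r^2$ and $Dr^2$ given $X$ and the past. They are functions of $|b|$ and $u^\top X$, and $\psi_2$ is odd in $u^\top X$. Expanding the square gives

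$$\mathbb E_i\Theta^2=\mathbb E_i[\psi_1(\bar e^2+\delta^2)]+\mathbb E_i[\psi_1(X^\top v)^2]+2v^\top\mathbb E_i[\psi_1\bar eX]+2\mathbb E_i[\psi_2\bar e\delta]+2v^\top\mathbb E_i[\psi_2\delta X].$$

By Lemma F.5(i) and (ii), the first term is $\sigma_e^2\mathbb E_ir^2+o_P(1)$ and the last three are $o_P(1)$. By rotational symmetry about $u$, the second term equals

$$(u^\top v)^2\,\mathbb E_i[\psi_1(u^\top X)^2]+\big(|v|^2-(u^\top v)^2\big)\,\mathbb E_i\Big[\psi_1\frac{k-(u^\top X)^2}{k-1}\Big]=|v|^2\,\mathbb E_ir^2+o_P(1).$$

Also $\mathbb E_i\Theta=\mathbb E_i[re]-(|b|+\gamma_n)u^\top v=o_P(1)$.

The variable $e_i+X_i^\top v_i$ is bounded in $L^4$, and $r_i$ is bounded in every $L^p$. Hence $\sup_i\mathbb E|\Theta_i|^3\le C$. This gives Lyapunov's condition and the uniform integrability of the conditional variances. By (9), (18) and (1), the conditional variance of the martingale in (16), divided by $n$, converges to the limit of

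$$\int_0^1\frac{N(\rho)m_2}{(1+m)^2}\Big\{\frac{\kappa\sigma_e^2}{m^2}+\frac{\lambda^2|\beta|^2}\kappa\Big\}dt=2\kappa\sigma_e^2\int_0^{\rho_*}\frac{s\,ds}{\mu(s)^2}+\frac{\lambda^2|\beta|^2\rho_*^2}\kappa .$$

By (3.2), this limit is $J^{*2}V/4$. The martingale central limit theorem (Hall and Heyde, 1980, Corollary 3.1) gives $w^\top U/\sqrt n\rightsquigarrow\mathcal N(0,J^{*2}V/4)$.

Finally, $w_i=D_i(1-Z_i^\top b)$, so (11) gives $w^\top\mathbf 1=O_P(\sqrt n)$ and $\bar D=o_P(1)$. Lemma F.5(iii) gives $\bar U=O_P(n^{-1/2})$, and $w^\top D/n=J_n(\lambda)\to J^*$. The limit law now follows from (12).

**Step 4: The variance estimator.** We have $|b|^2\to\rho_*^2$ and $|w|^2/n=J_n(\lambda)-\lambda|b|^2\to J^*-\lambda\rho_*^2$. Since $|\hat U-U|^2/n=o_P(1)$ and $\|G_n\|_{op}=O_P(1)$, we may replace $\hat U$ by $U$.

By (17), $\mathbb E_iU_i^2=|\beta|^2+\sigma_e^2+o_1(1)$ and $\mathbb E_i[X_iU_i]=\beta+o_1(1)$. The first relation gives $\hat s^2=|\beta|^2+\sigma_e^2+o_P(1)$. The calculation in Lemma F.3(ii), applied to the increments $(X_iU_i-\mathbb E_i[X_iU_i])/n$, gives

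$$|\mathbf X^\top U/n|^2=|\beta|^2+\kappa(|\beta|^2+\sigma_e^2)+o_P(1).$$

Hence $\hat R^2=|\beta|^2+o_P(1)$, and $\hat V\to V$. ∎

**Proof of Corollary 4.2.** Every sequence in $\mathcal P(R,\sigma)$ has a subsequence along which $|\beta|$ and $\sigma_e$ converge, and the proof of Theorem 4.2 applies along it. The limit $V$ is increasing in both quantities. At $(|\beta|,\sigma_e)=(R,\sigma)$ it equals $4\sigma^2/J^*(\lambda)$, because $\lambda R^2/\kappa=\sigma^2$. This gives the upper bound, and Theorem 3.2 gives the lower bound. ∎

## F Technical Lemmas

For $t\in[0,1]$ and $z>0$, let $m_1(t,z)$ be the unique positive root of $\kappa/m-t/(1+m)=z$, and put

$$m_2(t,z)=-\partial_zm_1=\Big\{\frac\kappa{m_1^2}-\frac t{(1+m_1)^2}\Big\}^{-1}.$$

**Lemma F.1.** *For admissible $\lambda$, the root $\rho_*$ exists and is unique, and $J^*$ is continuous in $\lambda$. The function $T$ is increasing, $c$ decreases to $\lambda$, and $m(t)=m_1(t,c(t))$ whenever $c(t)>0$. The relations (1) hold with $m_2(t)=\{\kappa/m(t)^2-t/(1+m(t))^2\}^{-1}$.*

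*Proof.* Write $y=1+\mu$, $y_\lambda=1+\mu_\lambda$ and $g(y)=y/(y-1)^2$. Since $\kappa y_\lambda/\mu_\lambda\ge1$,

$$\kappa y_\lambda^2/\mu_\lambda^2>1. \tag{19}$$

The values of $\rho$ with $\mu(0)>0$ form an interval $(0,\bar\rho)$. On this interval, the endpoint value $T(\rho)$ is

$$F(\rho)=\frac{2\kappa y_\lambda\mathcal I(\rho)}{N(\rho)},\qquad\mathcal I(\rho)=\int_0^\rho s\,g(y(s))\,ds,$$

and $F(0+)=0$.

If $\bar\rho<\infty$, then $\mu(s)=O(s)$ when $\rho=\bar\rho$, so $F\to\infty$ as $\rho\uparrow\bar\rho$ by Fatou's lemma. If $\bar\rho=\infty$, then, since $g$ is decreasing, $F(\rho)\ge\kappa y_\lambda^2\rho^2/(\mu_\lambda^2N(\rho))$. This exceeds one for large $\rho$ by (19). In both cases a root exists.

Since $\partial_\rho y=-2\gamma y/N(\rho)$ and $-yg'(y)\ge g(y)$, we have $\mathcal I'\ge\rho g(y_\lambda)+2\gamma\mathcal I/N$. At any root, therefore,

$$F'\ge\frac{2\rho}{N(\rho)}\Big(\frac{\kappa y_\lambda^2}{\mu_\lambda^2}-1\Big)>0 .$$

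This gives uniqueness, and continuity follows from the implicit function theorem.

Now fix $\rho=\rho_*$ and differentiate in $s$. Put $H=\kappa y^2/\mu^2-T$. Then $y'=2\gamma y/N$ and $T'=2sH/N$. Since $y/\mu$ is nonincreasing, $H'\le-2sH/N$. Also $H(\rho_*)>0$ by (19), so $H>0$ on $[0,\rho_*]$. Hence $T$ is increasing and $T(s)\asymp s^2$. With $m_2=y^2/H$, the equation for $T'$ is the second relation in (1).

Viewing $c=\kappa/\mu-T/y$ as a function of $s$,

$$c'=-\frac{H\mu'}{y^2}-\frac{T'}y=-\frac{T'(1+\gamma/s)}y .$$

This is the first relation in (1), and $c=\lambda$ at $s=\rho_*$. Finally,

$$\frac d{ds}\Big\{cs^2+2\kappa\int_0^s\frac{v\,dv}{\mu^2}\Big\}=c's^2+\frac{2sH}y=\frac{T'(1+\gamma s)}y .$$

Integrating over $[0,\rho_*]$ gives the last relation in (1). ∎

**Lemma F.2.** *For $p=1,2$, uniformly over $i\le n$ and $z$ in a compact subset of $(0,\infty)$,*

$$\mathbb E\Big(\frac1nX_i^\top(G_{i-1}+zI)^{-p}X_i-m_p(t_i,z)\Big)^2\to0 .$$

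*Proof.* Given $G_{i-1}$, the quadratic form has mean $n^{-1}\operatorname{tr}(G_{i-1}+zI)^{-p}$ and variance $O(1/n)$. Along any sequence with $i/n\to t>0$ and $z\to z_0$, this bounded trace converges in probability to $m_p(t,z_0)$. This is the Marčenko–Pastur theorem for i.i.d. entries (Bai and Silverstein, 2010, Chapter 3). If $t=0$, the same limit holds because $G_{i-1}$ has rank $o(n)$. Compactness gives uniformity.

Under (b), the rows are Gaussian rows multiplied by factors that tend to one uniformly. So this result and the Bai–Yin limits for the extreme eigenvalues carry over. ∎

**Lemma F.3.** *Let $c_j'$ be deterministic and nonincreasing, lying in a fixed compact subset of $(0,\infty)$, with $\Delta_j'=c_j'-c_{j+1}'\to0$ uniformly. Let $s_0$ be a bounded deterministic vector, and let $V_j$ be $\mathcal F_j$-measurable. Define*

$$P_j'=(G_{j-1}+c_j'I)^{-1},\qquad x_j=P_j'\Big(s_0+\frac1n\sum_{l<j}X_lV_l\Big),\qquad\varrho_j=V_j-X_j^\top x_j,$$

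$$\omega_j'=\frac1{1+m_1(t_j,c_j')},\qquad M_i'=\frac1n\sum_{j<i}\omega_j'P_j'\big(X_j\varrho_j-\mathbb E_j[X_j\varrho_j]\big).$$

*Suppose $\mathbb E|x_j|^4+\mathbb E[(1+|X_j|^4/k^2)\varrho_j^4]\le C$. Then $\mathbb E|M_i'|^4\le C$, and*

(i) $\displaystyle x_i=x_1+M_i'+\frac1n\sum_{j<i}P_j'\big\{\omega_j'\mathbb E_j[X_j\varrho_j]+n\Delta_j'x_j\big\}+o_1(1)$;

(ii) $\displaystyle|x_1+M_i'|^2=|x_1|^2+\frac1n\sum_{j<i}m_2(t_j,c_j')\,\omega_j'^2\,\mathbb E_j\varrho_j^2+o_1(1)$.

The moment condition holds in both applications. In Appendix D, $x_j$ is bounded and $\varrho_j$ has eight moments. In Appendix E, $|X_j|^2=k$ and $|x_j|^2\le C(1+\sum_le_l^2/n)$.

*Proof.* Drop the primes, and let $h_j=X_j^\top P_jX_j/n$. The exact recursion is

$$x_j^+=x_j+\frac{P_jX_j\varrho_j}{n(1+h_j)},\qquad x_{j+1}=x_j^++\Delta_jP_{j+1}x_j^+ .$$

From $P_{j+1}-P_j=P_{j+1}(\Delta_jI-X_jX_j^\top/n)P_j$ we obtain

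$$\mathbb E|P_{j+1}x_j^+-P_jx_j|\le C(n^{-1/2}+\Delta_j).$$

Since $\sum_j\Delta_j\le C$, replacing $P_{j+1}x_j^+$ by $P_jx_j$ costs $o_1(1)$ in total.

Let $\epsilon_j=(1+h_j)^{-1}-\omega_j$. It is bounded, and $\max_j\mathbb E\epsilon_j^4\to0$ by Lemma F.2. The martingale part of $n^{-1}\sum_jP_jX_j\varrho_j\epsilon_j$ has second moment at most

$$Cn^{-2}\sum_j\mathbb E[|X_j|^2\varrho_j^2\epsilon_j^2]=o(1).$$

Its predictable part is also $o_1(1)$, because Bessel's inequality gives $|\mathbb E_j[X_j\varrho_j\epsilon_j]|^2\le\mathbb E_j[\varrho_j^2\epsilon_j^2]$. This proves (i).

Let $d_j=M_{j+1}-M_j$. Then $\mathbb E|d_j|^4\le C/n^2$, and Burkholder's inequality in Hilbert space gives $\mathbb E|M_i|^4\le C$. Expand

$$|x_1+M_i|^2-|x_1|^2=2\sum_{j<i}(x_1+M_j)^\top d_j+\sum_{j<i}|d_j|^2 .$$

The first sum is a martingale whose increments have second moments $O(n^{-2})$. The same is true of $\sum_j(|d_j|^2-\mathbb E_j|d_j|^2)$. Both are therefore $o_1(1)$. Finally,

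$$\mathbb E_j|d_j|^2=\frac{\omega_j^2}n\Big\{\mathbb E_j\Big[\frac{X_j^\top P_j^2X_j}n\varrho_j^2\Big]-\frac{|P_j\mathbb E_j[X_j\varrho_j]|^2}n\Big\}.$$

Lemma F.2 and Bessel's inequality give (ii). ∎

**Lemma F.4.** *Let $\rho>0$ be fixed. Let $b$ and $M$ be deterministic sequences in $\mathbb R^k$, with $|b|$ bounded and $\|M\|_\infty\to0$. Put $\xi=|b-M|+\big||M|-\rho\big|$. Then, for a constant $C$ that does not depend on $\rho$,*

$$\big|\varphi(b)-\sqrt{2/\pi}\,b/\rho\big|\le C\xi/\rho+o(1).$$

*Proof.* If $\xi>\rho/2$, the left side is at most $2+\xi/\rho\le5\xi/\rho$. So suppose $\xi\le\rho/2$. Under (b), $\varphi(b)=\mathbb E|X_{11}|\,b/|b|$, and the claim follows from $\big||b|-\rho\big|\le\xi$.

Under (a), take any sequence of unit vectors $v$. Let $\mathcal B$ be the set of coordinates at which $|v_l|$ or $|b_l-M_l|$ exceeds $\|M\|_\infty^{1/2}$, and let $\mathcal S$ be its complement. The set $\mathcal B$ has $O(1/\|M\|_\infty)$ elements, so $|M_{\mathcal B}|\to0$. Hence, with $s=|b_{\mathcal S}|$,

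$$|b_{\mathcal B}|\le\xi+o(1),\qquad|s-\rho|\le\xi+o(1).$$

The coordinates of $v_{\mathcal S}$ and $b_{\mathcal S}$ tend to zero uniformly. By Lyapunov's theorem, $(X^\top v_{\mathcal S},X^\top b_{\mathcal S})$ is asymptotically Gaussian. It is independent of $(X^\top v_{\mathcal B},X^\top b_{\mathcal B})$.

Pass to subsequences along which both pairs converge in law. The limit of $X^\top b$ has no atoms, and $X^\top v$ is uniformly integrable. With $\Phi$ the standard normal distribution function, we obtain

$$v^\top\varphi(b)=\mathbb E\big[X^\top v_{\mathcal B}\{2\Phi(X^\top b_{\mathcal B}/s)-1\}\big]+\frac{2v_{\mathcal S}^\top b_{\mathcal S}}s\,\mathbb E\,\Phi'(X^\top b_{\mathcal B}/s)+o(1).$$

Since $\Phi$ and $\Phi'$ are Lipschitz, the right side is within $C|b_{\mathcal B}|/s+o(1)$ of $\sqrt{2/\pi}\,v_{\mathcal S}^\top b_{\mathcal S}/s$. Also

$$\big|v_{\mathcal S}^\top b_{\mathcal S}/s-v^\top b/\rho\big|\le(|s-\rho|+|b_{\mathcal B}|)/\rho .$$

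The claim follows because $v$ was arbitrary. ∎

**Lemma F.5.** *Suppose Assumption 1(b) holds. Let $g$ be jointly distributed with $X$, with $\mathbb Eg^2\le C$. Let $u$ be an independent uniform unit vector, and let $\psi=\psi(u^\top X)$ satisfy $\mathbb E\psi^2\le C$.*

(i) *$\mathbb E[\psi g\mid u]=\mathbb E\psi\,\mathbb Eg+O_{L^2}(k^{-1/2})$. The error is $O_{L^2}(k^{-1})$ if $\psi$ is even or $\mathbb E[Xg]=0$.*

(ii) *If $\mathbb Eg=0$, then $\mathbb E[\psi gX\mid u]=\mathbb E\psi\,\mathbb E[gX]+O_{L^2}(k^{-1/2})$ in Euclidean norm.*

(iii) *In the setting of Theorem 4.2, let $\mathcal G$ be generated by $D$ and the inner products $X_i^\top X_j$. There is $\mathcal C_n=O_P(1)$ such that every $\mathcal G$-measurable $q\in\mathbb R^n$ satisfies*

$$\mathbb E[(q^\top e)^2+(q^\top U)^2\mid\mathcal G]\le\mathcal C_n|q|^2 .$$

*Proof.* Let $f(X)=\mathbb E[g\mid X]$, and let $f_l$ be its spherical harmonic component of degree $l$. The harmonic spaces have dimensions $d_0=1$, $d_1=k$, and $d_l\ge(k+2)(k-1)/2$ for $l\ge2$. We use the Funk–Hecke and addition formulas (Dai and Xu, 2013, Chapter 1) in the forms

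$$\operatorname{Var}\big(\mathbb E[\psi g\mid u]\big)=\sum_{l\ge1}\frac{\|\psi_l\|^2\|f_l\|^2}{d_l},\qquad\mathbb E_O[f(Ox)f(Ox')]=\sum_{l\ge0}\|f_l\|^2Q_l(x^\top x'/k).$$

Here the norms are $L^2$ norms, $O$ is a Haar orthogonal matrix, and $Q_l$ is the Gegenbauer polynomial with $Q_l(1)=1$. In particular $Q_1(t)=t$. For independent $X_1$ and $X_2$, the variables $Q_l(X_1^\top X_2/k)$ are orthogonal, with second moments $1/d_l$.

Part (i) follows from the first formula.

For (ii), apply that formula to the product of $g$ with each coordinate of $X$, and sum. The degrees $l\ge2$ contribute at most $Ck\,\mathbb Eg^2/d_2=O(1/k)$. Degree one contributes at most $C\|\mathbb E[gXX^\top]\|_F^2/k$. This is $O(1/k)$, because $\mathbb Eg=0$ implies

$$\mathbb E[gX^\top BX]\le C\operatorname{Var}(X^\top BX)^{1/2}\le C\|B\|_F .$$

For (iii), the law of $(\mathbf X,D)$ is invariant under a common rotation of the $X_i$. Given $(\mathbf X,D)$, the pairs of potential outcomes are independent across units, and the law of each depends only on its own $X_i$.

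Let $g_i$ be one of $\bar e_i$, $\delta_i$ or $X_i^\top\beta$, all of which have mean zero. By the second formula, the matrix $(\mathbb E[g_ig_j\mid\mathcal G])_{i,j}$ equals

$$(\mathbb Eg^2-\|f_1\|^2)I+\|f_1\|^2\mathbf X\mathbf X^\top/k+\mathcal E,$$

where $\mathcal E$ has zero diagonal and $\mathcal E_{ij}=\sum_{l\ge2}\|f_l\|^2Q_l(X_i^\top X_j/k)$ for $i\ne j$. We have $\mathbb E\|\mathcal E\|_F^2\le Cn^2/d_2=O(1)$ and $\|\mathbf X\mathbf X^\top/k\|_{op}=O_P(1)$. So this matrix has operator norm $O_P(1)$. Apply the bound with weights $q_i$ for $\bar e_i$ and $X_i^\top\beta$, and with weights $q_iD_i$ for $\delta_i$. ∎
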